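\documentclass{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
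\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\w}{\mathsf w}
\newcommand{\RHom}{R\mathcal{H}om}

\begin{document}
\title{EPW sextics, EPW cubes and symmetric powers of K3 categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kapustka, Kapustka and Mongardi showed that the double EPW sextic and the double EPW cube of a general Lagrangian have Hodge isometric primitive second cohomology. We lift this to derived categories, for every Lagrangian without decomposable vectors. The sextic and the twisted cube give the symmetric square and cube of one K3 category, and the isometry is induced by a spherical functor from the sextic to the cube. More generally, we show that every $2n$-dimensional hyper-K\"ahler moduli space of stable objects on a K3 surface, or in the Kuznetsov component of a cubic or Gushel--Mukai fourfold, is twisted derived equivalent to the $n$-th symmetric power of the category.
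\end{abstract}
\maketitle

\section{Introduction}

Fix a complex vector space $W$ of dimension $6$ and a subspace $A\subset\bigwedge^3W$ which is Lagrangian for the wedge product and contains no non-zero decomposable vector. It determines an EPW sextic and an EPW cube,
\[
\textstyle X_A=\{[v]\in\mathbb P(W)\mid A\cap(v\wedge\bigwedge^2W)\neq0\},\qquad
Y_A=\{[U]\in G(3,W)\mid \dim A\cap(\bigwedge^2U\wedge W)\geq2\},
\]
with canonical double covers $\widetilde X_A$ and $\widetilde Y_A$ \cite{O1,IKKR,DK3}. For general $A$ these covers are hyper-K\"ahler manifolds of $K3^{[2]}$ and $K3^{[3]}$ type. For such $A$, Kapustka, Kapustka and Mongardi \cite[Theorem 1.1]{KKM} proved that $H^2_\prim(\widetilde X_A,\ZZ)$ and $H^2_\prim(\widetilde Y_A,\ZZ)$ are Hodge isometric for the Beauville--Bogomolov--Fujiki (BBF) forms.

The Lagrangian also determines a K3 category $\Ku(A)$, the Kuznetsov component of any Gushel--Mukai (GM) fourfold attached to $A$ \cite{DK1,KP1,KP2}. For a K3 category $\cA$ we write $\cA^{[n]}$ for the category of $\mathfrak S_n$-equivariant objects of $\cA^{\boxtimes n}$. Our main result lifts the isometry of \cite{KKM} to derived categories, with no generality assumption.

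\begin{thm}\label{thm:main}
Let $A$ be any Lagrangian without decomposable vectors. There are projective hyper-K\"ahler resolutions $X\to\widetilde X_A$ and $Y\to\widetilde Y_A$, each an isomorphism if its target is smooth, with the following properties.
\begin{enumerate}
\item There are a class $\theta\in\operatorname{Br}(Y)$ with $\theta^2=1$ and Fourier--Mukai equivalences
\[D^b(X)\simeq\Ku(A)^{[2]},\qquad D^b(Y,\theta)\simeq\Ku(A)^{[3]}.\]
\item There is a kernel $\cS\in D^b(X\times Y)$ whose functor $S\colon D^b(X)\to D^b(Y)$ is spherical, and whose right adjoint satisfies $S^*S\cong\id\oplus\id[-2]$.
\item Use the BBF form to view the K\"unneth component of $c_2(\cS)$ in $H^2(X)\otimes H^2(Y)$ as a map $H^2(X,\ZZ)\to H^2(Y,\ZZ)$. On primitive classes this map is $4\phi$, where $\phi\colon H^2_\prim(X,\ZZ)\to H^2_\prim(Y,\ZZ)$ is a bijective Hodge isometry.
\end{enumerate}
\end{thm}

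By (2), the comparison extends beyond degree two: $S$ embeds the integral Hodge structure $K_{\mathrm{top}}(X)$ in $K_{\mathrm{top}}(Y)$, doubling the Euler form, and it embeds $CH^*(X)_{\mathbb Q}$ in $CH^*(Y)_{\mathbb Q}$. The equivalence for the sextic in (1) is due to Li Bassi \cite[Theorems 1.1 and 1.3]{LB}, who also proved that $D^b(\widetilde Y_A)\not\simeq\Ku(A)^{[3]}$ for very general $A$ \cite[Theorem 1.4]{LB}. So the twist cannot be removed. The theorem of \cite{KKM} is an input of our proof; it serves to identify $Y$ with a moduli space.

Part (1) is a case of a result valid in every dimension.

\begin{thm}\label{thm:all}
Let $\cA$ be the derived category of a projective K3 surface, or the Kuznetsov component of any smooth cubic or GM fourfold. Let $v$ be a primitive algebraic Mukai vector with $v^2=2n-2\geq2$, and let $\sigma$ be a $v$-generic stability condition in the distinguished component. Put $M=M_\sigma(v)$, and let $\theta\in\operatorname{Br}(M)$ be the twist of the universal object. Then there is a Fourier--Mukai equivalence
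\[D^b(M,\theta^{-n})\simeq\cA^{[n]}.\]
\end{thm}

For the variety of lines of a cubic fourfold this is Galkin's conjecture, studied in \cite{BH} and proved by Kemboi and Segal \cite{KS}. The GM case with $n=2$ is in \cite{LB}. For larger $n$, Zhang \cite{Zh} proved equivalences of this kind on K3 surfaces under numerical assumptions, and Hartlieb and Shah \cite{HS} treated special cubic fourfolds. Pertusi \cite[Section 5]{Pe2} asks for a version of Galkin's conjecture for all $M_\sigma(v)$, and Theorem \ref{thm:all} provides one. By \cite{LPZ} it applies to every Lehn--Lehn--Sorger--van Straten eightfold.

The Mukai lattice of $\Ku(A)$ contains two distinguished orthogonal algebraic classes $\lambda_1,\lambda_2$ of square $2$.

\begin{cor}\label{cor}
Let $a,b$ be coprime with $a+b$ odd, and let $\sigma$ be generic. Then
$D^b(M_\sigma(a\lambda_1+b\lambda_2))\simeq\Ku(A)^{[a^2+b^2+1]}$ for every $A$ without decomposable vectors.
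\end{cor}

The case $(a,b)=(1,2)$ is left open in \cite{LB}, where the statement is disproved for $a+b$ even and $A$ very general.

To prove Theorem \ref{thm:all} we use external powers of the universal object, which give functors
\[(\cA^{\mathrm{op}})^{[n-2]}\longrightarrow D^b(M,\theta^{-n})\longrightarrow\cA^{[n]}.\]
They behave like the weights $3,1,-1$ of a categorical $\mathfrak{sl}_2$-action, such as the Brill--Noether action of \cite{AT}. In a full action the weights $\pm1$ are equivalent by the theorem of Chuang and Rouquier \cite{CR}. We do not have the other weight spaces, and the main step is to show that three suffice.

Section 2 fixes conventions and realizes $X$ and $Y$ as moduli spaces. Section 3 establishes the relations between the two functors above. Section 4 studies actions on three weight spaces and proves Theorem \ref{thm:all}. Section 5 contains the proofs of Theorem \ref{thm:main} and Corollary \ref{cor}.

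\section{Preliminaries}

\subsection{Categories}
Our triangulated categories are idempotent complete and come with smooth and proper dg enhancements. A functor between them means a kernel, and $\Hom^*(G,G')$ is computed between kernels, so it is finite dimensional. We write $G^*$ for the right adjoint, with unit $\eta_G$ and counit $\varepsilon_G$. If the source and target are Calabi--Yau of dimensions $d$ and $d'$, the left adjoint is $G^*[d'-d]$. We omit identity factors when no confusion can arise. For instance, $x\in\End^*(G)$ also denotes the induced endomorphism of $G^*G$.

Let $\cA\subset D^b(Z)$ be as in Theorem \ref{thm:all}, and let $\cA^\vee\simeq\cA^{\mathrm{op}}$ be its image under derived duality. The category $\cA^{[k]}\subset D^b([Z^k/\mathfrak S_k])$ is Calabi--Yau of dimension $2k$. By \cite{No,ABL},
\[\textstyle\bigoplus_kHH_*(\cA^{[k]})t^k\cong\Sym\bigl(\bigoplus_{i\geq1}HH_*(\cA)t^i\bigr).\]
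Hence $HH^*(\cA^{[k]})=\End^*(\id)$ vanishes in negative degrees and is $\CC$ in degree $0$. For $k=2$ it has total dimension $324$. The same holds for $\cA^\vee$.

\subsection{Moduli spaces}\label{ss:moduli}
The space $M$ of Theorem \ref{thm:all} is a projective manifold of $K3^{[n]}$ type, and the Mukai map is a Hodge isometry $v^\perp\cong H^2(M,\ZZ)$ \cite{BM,BLM,PPZ}. We regard $D^b(M,\theta^j)$ as the category of complexes of weight $j$ on the moduli gerbe. The universal object $\cE$ has weight $1$ and fibres $E_m$.

Let $\cF$ be the twisted perfect complex on $M\times M$ with fibres $R\Hom(E_m,E_{m'})$, studied for K3 surfaces in \cite{MM}, and let $\Delta$ be the diagonal. Stability, Serre duality and the Kodaira--Spencer isomorphism give the following.
\begin{itemize}
\item[(a)] Off $\Delta$ we have $\cF=\mathcal V[-1]$, with $\mathcal V$ a vector bundle of rank $2n-2$.
\item[(b)] Near a point of $\Delta$, the complex $\cF$ has the form $\cO\to\cO^{2n}\to\cO$ in degrees $0,1,2$, and the entries of the first map generate the ideal of $\Delta$. The cohomology sheaves of the derived restriction $\cF|_\Delta$ are $\cO_M,T_M,\cO_M$.
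\item[(c)] Exchanging the two factors transforms $\cF$ into $\cF^\vee[-2]$.
\item[(d)] Fix $m_0\in M$. The line bundle $\cL=\det\RHom(E_{m_0},\cE)^{-1}$ has weight $2n-2$, and $\det\cF\cong\cL\boxtimes\cL^{-1}$ by the see-saw principle.
\item[(e)] The algebra $\Ext^*(E_m,E_m)$ is isomorphic to $H^*(C)$ for a curve $C$ of genus $n$. So the derived fibre of $\Sym^k\cF$ at $(m,m)$ is $H^*(C^{(k)})$. By \cite{Mac}, this algebra is generated by $H^1$ and by the sum $p$ of the point classes of the $k$ factors.
\end{itemize}
Here and below $\RHom$ is taken relative to the moduli space. These properties also hold for $\cE[1]$, and for the family $\cE^\vee$ in $\cA^\vee$. Section 3 and Proposition \ref{prop:sph} therefore apply to those families too.

\subsection{The EPW varieties}
Smooth double EPW sextics are identified with moduli spaces in \cite{LB}, and very general cubes in \cite{KKM}. The same method gives the general case.

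\begin{prop}\label{prop:mod}
After possibly exchanging $\lambda_1$ and $\lambda_2$, there is a generic stability condition $\sigma$ on $\Ku(A)$ such that $X=M_\sigma(\lambda_1)$ and $Y=M_\sigma(\lambda_1+\lambda_2)$ are crepant resolutions of $\widetilde X_A$ and $\widetilde Y_A$. The Mukai maps identify both primitive lattices with $\Lambda=\langle\lambda_1,\lambda_2\rangle^\perp$.
\end{prop}

\begin{proof}
By \cite{O2,O3,Ri}, the two covers have small projective resolutions $X'$ and $Y'$ of $K3^{[2]}$ and $K3^{[3]}$ type, whose periods are the values at $A$ of the extended period maps. The polarizations pull back to nef classes $h$, of square $2$ on $X'$, and of square $4$ and divisibility $2$ on $Y'$. By \cite[Corollary 6.1]{KKM}, \cite[Section 5]{DK2} and \cite[Proposition 3.1]{Pe1}, both lattices $h^\perp$ are Hodge isometric to $\Lambda$.

In each case $H^2$ is an even overlattice of index $2$ of $\Lambda\oplus\ZZ h$. It is determined by an element of $\Lambda^\vee/\Lambda\cong(\ZZ/2)^2$ of square $-h^2/4$ modulo $2$. Two elements have square $-1/2$, and they give $\lambda_1^\perp$ and $\lambda_2^\perp$. One has square $-1$, and it gives $(\lambda_1+\lambda_2)^\perp$. So we may assume that the isometries extend to $H^2(X',\ZZ)\cong\lambda_1^\perp$ and $H^2(Y',\ZZ)\cong(\lambda_1+\lambda_2)^\perp$. The sign of the image of $h$ can be chosen freely.

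The lattice $\Lambda$ has no algebraic class of square $-2$. Indeed, a non-zero multiple of such a class would be effective on $X'$ \cite[Section 9]{Ma}, and would be contracted by the small resolution. By \cite[Theorem 1.4]{PPZ} there is then a stability condition $\sigma_0$ whose central charge spans the plane $\langle\lambda_1,\lambda_2\rangle_{\mathbb R}$. Take $\sigma$ generic and close to $\sigma_0$. The positivity lemma \cite[Theorem 4.1]{BM}, \cite[Theorem 21.25]{BLM}, applied to $\sigma_0$, shows that a generator $h'$ of $v^\perp\cap\langle\lambda_1,\lambda_2\rangle$ is nef on $M_\sigma(v)$, for $v=\lambda_1$ and $v=\lambda_1+\lambda_2$.

Choose signs so that $h$ maps to $h'$. Our Hodge isometries then preserve orientation, so they are parallel transport operators, as $n\leq3$ \cite[Lemma 9.2]{Ma}. By \cite[Theorem 1.6]{Ma}, each is induced by a birational map $f$ followed by a product of reflections in prime exceptional divisors. Both $f_*h$ and $h'$ lie in the closed fundamental chamber of this reflection group, so $f_*h=h'$. Thus the section rings of $h$ and $h'$ agree, and a multiple of $h'$ defines the required crepant morphism.
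\end{proof}

A crepant resolution of a smooth variety is an isomorphism. So $X=\widetilde X_A$ and $Y=\widetilde Y_A$ whenever the respective cover is smooth.

\section{The correspondences}

Let $k\in\{n-1,n\}$ and $l=2n-2-k$. Consider
\[
\cB=(\cA^\vee)^{[l]}\xrightarrow{\ P\ }\cC=D^b(M,\theta^{-k})\xrightarrow{\ F\ }\cD=\cA^{[k]},
\]
\[
P(U)=\RHom\bigl((\cE^\vee)^{\boxtimes l},U\bigr)^{\mathfrak S_l}\otimes\cL^{-1},\qquad
F(V)=R\mathrm{pr}_{Z^k*}\bigl(V\otimes\cE^{\boxtimes k}\bigr).
\]
By the K\"unneth formula, Serre duality and (d), we have as kernels on $M\times M$
\begin{equation}\label{eq:kernels}
F^*F=\Sym^k\cF\,[2n],\qquad PP^*=\Sym^l(\cF^\vee)\otimes(\det\cF)^{-1}.
\end{equation}
In the same way,
\begin{equation}\label{eq:ends}
\End^*(F)=H^*(M,\Sym^k\cF|_\Delta),\qquad\End^*(P)=H^*(M,\Sym^l\cF|_\Delta).
\end{equation}
In particular $\End^0(F)=\End^0(P)=\CC$. Put $\cH=\Sym^k\cF\otimes\Sym^l\cF\otimes\det\cF$, which is untwisted. Adjunction gives
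\begin{equation}\label{eq:mates}
\End^i(FP)=\Hom^i(PP^*,F^*F)=H^{2n+i}(M\times M,\cH).
\end{equation}

\begin{prop}\label{prop:rel}
We have $\End^{-4}(FP)=0$. There are $x\in\End^2(F)$, $y\in\End^2(P)$ and $\tau\in\End^{-2}(FP)$ such that
\begin{equation}\label{eq:NH}
x\tau-\tau y=\tau x-y\tau=1,\qquad\tau^2=0,
\end{equation}
and such that the morphism $s\colon PP^*[2]\to F^*F$ corresponding to $\tau$ has the following properties.
\begin{enumerate}
\item If $k=n-1$, then $s$ is an isomorphism.
\item If $k=n$, then $(\eta_F,s)\colon\id\oplus PP^*[2]\to F^*F$ is an isomorphism, and $x$ does not come from $\End^2(\id_\cC)$.
\end{enumerate}
\end{prop}

For $k=n=2$, the splitting in (2) is \cite[Lemma 3.2]{LB}. We first construct $s$, in two lemmas.

\begin{lem}\label{lem:loc}
The restriction of $H^i(M\times M,\cH)$ to the complement of $\Delta$ is bijective for $i\leq2n-2$. For $i=2n$ its kernel has dimension at most $1$.
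\end{lem}

\begin{proof}
By (b), near a point of $\Delta$ the complex $\cH$ consists of vector bundles in non-negative degrees. It starts with $\cO$, and the entries of its first differential generate $I_\Delta$. As $\Delta$ has codimension $2n$, the local cohomology sheaves $\underline H^i_\Delta(\cH)$ vanish for $i<2n$, and $\underline H^{2n}_\Delta(\cH)$ is killed by $I_\Delta$. Therefore
\[H^{2n}_\Delta(\cH)=\Ext^{2n}(\cO_\Delta,\cH)=H^0(M,\cH|_\Delta)=\CC.\]
The long exact sequence of local cohomology gives the result.
\end{proof}

Off $\Delta$, the complex $\cH$ is a vector bundle in degree $2n-2$. Hence $\End^{-4}(FP)=0$. Symmetrization makes $\cH_0=\Sym^{2n-2}\cF\otimes\det\cF$ a direct summand of $\cH$, and $\cH_0=\cO[2-2n]$ off $\Delta$. By Lemma \ref{lem:loc} the section $1$ extends to a class in $H^{2n-2}(\cH_0)$. Through \eqref{eq:mates} this class defines $s$ and $\tau$, and $\tau^2=0$ for degree reasons. Off $\Delta$, the map $s$ is a non-zero multiple of the standard isomorphism $\bigwedge^l\mathcal V^\vee\otimes\det\mathcal V\cong\bigwedge^k\mathcal V$.

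\begin{lem}\label{lem:iso}
The map $s$ for $k=n-1$, and the map $(\eta_F,s)$ for $k=n$, are isomorphisms.
\end{lem}

\begin{proof}
Let $Q$ be the cone. It is supported on $\Delta$. By (b) and \eqref{eq:kernels} it is locally a complex of vector bundles in degrees $\geq-2n-1$. Since $Q$ equals its local cohomology along $\Delta$, it lies in $D^{\geq-1}$. It remains to see that $Q\in D^{\leq-2}$.

The complex $PP^*[2]$ lies in $D^{\leq-2}$, and so does $F^*F$ if $k=n-1$. If $k=n$, it suffices to show that the cone of $\eta_F$ lies in $D^{\leq-2}$. Off $\Delta$ this cone sits in degree $-n$. On the derived fibre at $(m,m)$, the map $\eta_F$ is the shift by $2n$ of
\begin{equation}\label{eq:AJ}
F\colon\Ext^*(\cO_m,\cO_m)\to\Ext^*(F\cO_m,F\cO_m)=H^*(C^{(n)}).
\end{equation}
This algebra map is bijective in degree $1$. So it is identified with pull-back along the birational map from $C^{(n)}$ to the Jacobian. It is thus injective, and bijective in degrees $2n-1$ and $2n$, as required.
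\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rel}]
The map $HH^2(\cA)\to\Ext^2(E_m,E_m)$ is Serre dual to the map $\End(E_m)\to HH_0(\cA)$ sending the identity to $\ch(E_m)$. This class is non-zero because $\chi(E_m,E_m)\neq0$. So we can choose $\xi\in HH^2(\cA)$ acting non-trivially on a given $E_m$.

Summing $\xi$ over the factors gives classes $\xi_\cD\in HH^2(\cD)$ and $\xi_\cB\in HH^2(\cB)$, which are central in $\End^*(FP)$. The class $\xi$ also induces $\xi_\cF\in\Ext^2(\cF,\cF)$. By (c), its trace has the form $-\gamma\otimes1-1\otimes\gamma$, with $\gamma\in H^2(M,\cO_M)\subset HH^2(\cC)$. Under \eqref{eq:mates}, the classes $\xi_\cD$ and $\xi_\cB$ act on $\cH$ by the derivations that $\xi_\cF$ induces on $\Sym^k\cF$ and $\Sym^l\cF$. The classes $\gamma\otimes1$ and $1\otimes\gamma$ act by composition with $\gamma$ on the two sides. So the operator
\[D=\xi_\cD+\xi_\cB+\tr\xi_\cF\]
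preserves $\cH_0$, and $Ds$ corresponds to $(\xi_\cD+\xi_\cB)\tau-\gamma\tau-\tau\gamma$.

Off $\Delta$, the derivation acts on $\bigwedge^{2n-2}\mathcal V$ by $-\tr\xi_\cF$, so $Ds$ vanishes there. The morphism $\eta_F\varepsilon_P$ also vanishes off $\Delta$. It corresponds to $\id_{FP}$, so it is non-zero. Lemma \ref{lem:loc} now gives
\[(\xi_\cD+\xi_\cB)\tau-\gamma\tau-\tau\gamma=c,\qquad c\in\CC.\]

We claim that $c\neq0$. Let $w\in H^{2n-2}(C^{(2n-2)})$ be the value of $s$ in the derived fibre of $\cH_0$ at $(m,m)$. It is non-zero, since $s$ is split injective. Tangent vectors act on derived fibres through the Atiyah class, and they kill the value of any global cohomology class. Those tangent to one factor of $M\times M$ act by multiplication by $H^1(C^{(2n-2)})$. So $H^1$ kills $w$. The operator $D$ acts on the fibre as a non-zero multiple of $p$. If $c=0$, then $w$ is killed by all the generators in (e). This contradicts Poincar\'e duality, as $w$ is not of top degree.

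Rescale $\xi$ so that $c=1$. Then $x=\xi_\cD-\gamma$ and $y=\gamma-\xi_\cB$ satisfy \eqref{eq:NH}. For $k=n\geq2$, the class $x$ acts on $F\cO_m$ as a non-zero multiple of $p$, and $p$ is not in the image of \eqref{eq:AJ}. This proves the last assertion.
\end{proof}

\section{Actions on three weight spaces}

We work in $\CC$-linear additive $2$-categories with graded $2$-morphisms. The generators below have even degree, so no signs arise from interchanging them.

\begin{defn}
A \emph{three-weight action} consists of non-zero $1$-morphisms $\cB\xrightarrow{P}\cC\xrightarrow{F}\cD$ with right adjoints, and of $x\in\End^2(F)$, $y\in\End^2(P)$, $\tau\in\End^{-2}(FP)$, subject to the following conditions.
\begin{itemize}
\item[(A1)] $\End^0(\id)=\CC$ for all three objects, $\End^{-4}(FP)=0$, and \eqref{eq:NH} holds.
\item[(A2)] If $s$ corresponds to $\tau$, then $(\eta_F,s)\colon\id\oplus PP^*[2]\to F^*F$ has an inverse $(\pi,\kappa)$.
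\item[(A3)] $\pi$ is the counit of an adjunction $F^*\dashv F$, with unit $\upsilon$. The morphism $\zeta=\kappa x\eta_F$ is the unit of an adjunction $P^*[4]\dashv P$, with counit $t$.
\end{itemize}
\end{defn}

We give $\cB,\cC,\cD$ the weights $3,1,-1$. A \emph{word} is a composite of $P,F,P^*,F^*$. An \emph{expression} is a homogeneous linear combination of formal horizontal and vertical composites of $x,y,\tau$ and the eight units and counits. An expression can be evaluated in any three-weight action.

\begin{thm}\label{thm:three}
Given a three-weight action on smooth proper dg categories, there is a fully faithful functor $\Theta\colon\cC\to\cD$. It is obtained from $F$ by iterated cones with summands of shifts of the functors $F(PP^*)^i$, $i\geq1$.
\end{thm}

The braid relation of an $\mathfrak{sl}_2$-action involves four weights, so we cannot appeal to it. We show instead that all relations of Lauda's $2$-category which make sense in three weights hold modulo a nilpotent ideal. This suffices to lift the Rickard complex. The method draws on the reduction to minimal categorifications in \cite{CR}, on the generating series of \cite{BSW}, and on the recovery of relations from adjunctions and degrees in \cite{CL,Br}.

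\subsection{Relations}
Let $x^*$ and $y^*$ be the endomorphisms of $F^*$ and $P^*$ adjoint to $x$ and $y$. We call $x,y,x^*,y^*$ the \emph{dots}. By adjunction, \eqref{eq:NH} becomes $xs=sy+\eta_F\varepsilon_P$ and $x^*s=sy^*+\eta_F\varepsilon_P$. Put $b=\pi x\eta_F$. In the decomposition (A2), the two dots of $F^*F$ are therefore
\begin{equation}\label{eq:mat}
x=\begin{pmatrix}b&\varepsilon_P\\ \zeta&y\end{pmatrix},\qquad
x^*=\begin{pmatrix}b&\varepsilon_P\\ \zeta&y^*\end{pmatrix}.
\end{equation}
They commute, so $y\zeta=y^*\zeta$. Also $\pi x=\pi x^*$. Thus $x^*$ and $y^*$ are adjoint to $x$ and $y$ for the adjunctions in (A3) too. Since $\varepsilon_P(y-y^*)=0$, every polynomial $q$ satisfies
\begin{equation}\label{eq:diag}
q(x,x^*)(x-x^*)=\operatorname{diag}\bigl(0,\ q(y,y^*)(y-y^*)\bigr).
\end{equation}
Consider the Laurent series in $u^{-1}$
\[\beta(u)=u-b-\varepsilon_P(u-y)^{-1}\zeta,\]
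with coefficients in $\End^*(\id_\cC)$. Inverting the matrix $u-x$ gives
\begin{equation}\label{eq:res}
(u-x)^{-1}\eta_F\,\beta(u)=\eta_F+s\,(u-y)^{-1}\zeta.
\end{equation}

\begin{lem}\label{lem:bubble}
We have $ty^2\eta_P=-1$ and $\varepsilon_F\upsilon=1$. Moreover,
\[
\beta(u)PP^*=\Bigl(\frac{u-y^*}{u-y}\Bigr)^2PP^*\beta(u),\qquad
\beta(u)F^*F=\Bigl(\frac{u-x^*}{u-x}\Bigr)^2F^*F\beta(u).
\]
\end{lem}

\begin{proof}
For $z\in\End^*(FP)$ put $\ell(z)=Pt\circ\kappa P\circ F^*z\circ\eta_FP\in\End^*(P)$. We apply $\ell$ to the identity
\[\tau(u-x)^{-1}=(u-y)^{-1}\tau+(u-x)^{-1}(u-y)^{-1},\]
which follows from \eqref{eq:NH}. The left side gives $0$, since $Pt\circ\kappa P\circ F^*\tau$ lies in $\Hom^{-4}(F^*FP,P)\cong\End^{-4}(FP)$. As $F^*\tau\circ\eta_FP=sP\circ P\eta_P$, the first term on the right gives $Ph(u)$, where $h(u)=t(u-y)^{-1}\eta_P$. By \eqref{eq:res} and the triangle identity for $(\zeta,t)$, the second gives $(u-y)^{-2}\beta(u)^{-1}P$. Hence
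\[\beta(u)^{-1}P=-(u-y)^2Ph(u).\]
The leading coefficient shows that $ty^2\eta_P=-1$. This identity and its adjoint give the formula for $PP^*$. The formula for $F^*F$ follows from it, because \eqref{eq:diag} gives
\[\frac{u-x^*}{u-x}=\operatorname{diag}\Bigl(1,\frac{u-y^*}{u-y}\Bigr).\]

Finally, consider $\varepsilon_FF\circ F(s\kappa)\circ\upsilon F\in\End^0(F)$. Since $s\kappa=1-\eta_F\pi$, it equals $(\varepsilon_F\upsilon-1)\id_F$. By adjunction, $F\kappa\circ\upsilon F=\tau'P^*\circ F\zeta$ for some $\tau'\in\End^{-2}(FP)$. Also $\varepsilon_FF\circ Fs=F\varepsilon_P\circ\tau P^*$. Their composite vanishes, as $\tau\tau'\in\End^{-4}(FP)=0$.
\end{proof}

Together with $\pi\eta_F=1$, this shows that the identity is a summand of a shift of each of $P^*P$, $FF^*$ and $F^*F$.

By a \emph{representation} we mean a $2$-functor sending $\cB,\cC,\cD$ to categories of modules over linear categories with shift. We require that there is a non-zero module of weight $1$, that $\End^*(L)=\CC$ for every simple module $L$, and that $x$ is nilpotent. The four functors are then exact, having adjoints on both sides, and $P,F,F^*$ are faithful.

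\begin{lem}\label{lem:transport}
In a representation, let $f$ and $g$ be polynomials in $u$ whose coefficients are commuting endomorphisms, of even degree, of a module $V$.
\begin{enumerate}
\item Suppose $V$ has weight $1$ and $f=\beta g$ on $V$. Then $f(x)=0$ on $FV$ if and only if $g(y^*)=0$ on $P^*V$. In that case $f(y)(y-y^*)=0$ on $PP^*V$, and $g(x^*)(x^*-x)=0$ on $F^*FV$.
\item Suppose $V$ has weight $3$ and $f(y)=0$ on $PV$. Then $\frac{f(x)-f(y)}{x-y}=0$ on $FPV$.
\item Suppose $V$ has weight $-1$ and $g(x^*)=0$ on $F^*V$. Then $\frac{g(y^*)-g(x^*)}{y^*-x^*}=0$ on $P^*F^*V$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiply \eqref{eq:res} by $g(u)$ and take the coefficient of $u^{-1}$. This gives $f(x)\eta_F=s\,g(y^*)\zeta$, and the equivalence in (1) follows by adjunction. The rest of (1) follows from \eqref{eq:diag}.

For (2), let $q$ be the quotient in the statement. By \eqref{eq:NH}, $q=f(x)\tau-\tau f(y)=f(x)\tau$. So $q\tau=0$, and $q=q(x\tau-\tau y)=0$. Part (3) is the same, because $(y^*,x^*,-\tau^*)$ satisfy \eqref{eq:NH} on $P^*F^*$.
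\end{proof}

\subsection{Minimal modules}
Fix a representation. Let $a\geq1$ be the least integer such that $x^a=0$ on $FV$ for some non-zero module $V$. This vanishing passes to subquotients, so it holds for some simple module $L$. We call $L$ a \emph{minimal module} of \emph{exponent} $a$.

On a simple module we have $\beta(u)=u$. By Lemma \ref{lem:transport}(1), we get $(y^*)^{a-1}=0$ on $P^*L$, and no smaller power of $y^*$ vanishes on $P^*V$ for any $V\neq0$. In particular $P^*L=0$ if $a=1$.

\begin{lem}\label{lem:uni}
Filter each module below by the images of the powers of its dot. There is a simple module $L_{-1}$ such that, up to shifts, the successive quotients of $FL$ are $a$ copies of $L_{-1}$, and those of $F^*L_{-1}$ are $a$ copies of $L$. If $a>1$, there is likewise a simple module $L_3$ such that $P^*L$ gives $a-1$ copies of $L_3$, and $PL_3$ gives $a+1$ copies of $L$.
\end{lem}

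\begin{proof}
Let $V$ have weight $3$, with $y^{a+1}=0$ on $PV$. We claim that $\ker y=\im y^a$ on $PV$. By Lemma \ref{lem:transport}(2), we have $\sum_{i+j=a}x^iy^j=0$ on $FPV$. Let $w$ be an element of $FPV$ with $yw=0$. Then $w=x\tau w$. Also $xy\tau w=0$, since $xy$ commutes with $\tau$. Therefore
\[x^{a-1}w=x^a\tau w=-y^a\tau w.\]
So $x^{a-1}$ vanishes on $F(\ker y/\im y^a)$, and the claim follows from the minimality of $a$. Consequently $y$ identifies the $a+1$ successive quotients of $PV$ with one another.

Similarly, if $V$ has weight $-1$ and $(x^*)^a=0$ on $F^*V$, then $x^*$ identifies the $a$ successive quotients of $F^*V$. This is trivial for $a=1$. For $a>1$ it is the same argument, applied to $(y^*,x^*,-\tau^*)$.

Now let $I=\sum_{i<a}x^i\eta_F(L)\subset F^*FL$. It is stable under both dots, it has length at most $a$, and its composition factors are shifts of $L$. In (A2) it decomposes as $L\oplus I'$, with $I'$ of length at most $a-1$. By \eqref{eq:mat}, the dots $x,x^*$ act as $y,y^*$ on $F^*FL/I=PP^*L/I'$. Hence $y^a$ maps $PP^*L$ into $I'$, and $(x^*)^{a-1}$ maps $F^*FL$ into $I$.

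Take any refinement of the filtration of $P^*L$, with non-zero quotients $V_i$. They are killed by $y^*$, so $y^{a+1}=0$ on $PV_i$ by Lemma \ref{lem:transport}(1). By the claim, $y^aPV_i\neq0$. It is a submodule of the corresponding graded piece of $I'$. So the refinement has at most $a-1$ steps. The original filtration already has $a-1$ steps. Its quotients are therefore simple, they are identified by $y^*$, and each $y^aPV_i$ is a shift of $L$. This proves the assertions on $L_3$. Those on $L_{-1}$ follow in the same way, using $I$.
\end{proof}

\begin{prop}\label{prop:univ}
Let $e$ be an expression between two words with source $\cC$. Whether $e$ vanishes on a minimal module $L$ depends only on the exponent $a$, and not on the action or the representation.
\end{prop}

\begin{proof}
\emph{Step 1: the action of the dots.} For each word $\w$ with source $\cC$ we define a graded ring $R_\w$ and monic polynomials $f_\w,g_\w\in R_\w[u]$. They depend only on $\w$ and $a$. For the empty word, take $\CC$, $u^a$ and $u^{a-1}$. For $G\in\{P,F\}$ with dot $z$, put
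\[R_{G\w}=R_\w[z]/(f_\w(z)),\qquad f_{G\w}=f_\w/(u-z),\qquad g_{G\w}=(u-z)g_\w.\]
For $G\in\{P^*,F^*\}$, exchange the roles of $f$ and $g$. If $a=1$, the words passing through $\cB$ give the zero ring.

We claim that for every $\w\colon\cC\to\cC$ the dots make $R_\w$ act on $\w L$, and that on $\w L$ we have
\[f_\w=\beta g_\w,\qquad f_\w(x)=0,\qquad g_\w(y^*)=0.\]
This holds for the empty word. Assume it for $\w$, and let $\w'$ be $PP^*\w$ or $F^*F\w$. Lemma \ref{lem:transport}(1) shows that $R_{\w'}$ acts, and Lemma \ref{lem:bubble} gives the first identity. Part (2) or (3) of Lemma \ref{lem:transport} gives one of the other two, and part (1) gives the last. It follows that $R_\w$ acts on $\w L$ for every word with source $\cC$.

\emph{Step 2: passing to linear maps.} By Lemma \ref{lem:uni}, exactness and induction, $\w L$ has length $\dim R_\w$, and its quotient by the dots is simple. Denote this quotient by $\overline{\w L}$. So the filtration by the submodules $R_\w^{\geq i}\cdot\w L$ has associated graded $R_\w\otimes\overline{\w L}$.

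Fix identifications, up to shift, of $\overline{F^*FL}$ and $\overline{PP^*L}$ with $L$. By induction they identify every $\overline{\w L}$ with a shift of $L$, $L_{-1}$ or $L_3$. Distinct shifts of a simple module are not isomorphic. Hence every morphism $\alpha\colon\w L\to\w'L$ respects the filtrations, up to a shift of indices, and induces a homogeneous linear map $\gr\alpha\colon R_\w\to R_{\w'}$. For the same reason $\gr\alpha=0$ implies $\alpha=0$. This construction respects composition. If $G$ is one of the four functors and $z$ is its dot, then $\gr(G\alpha)(z^ir)=z^i\gr\alpha(r)$.

It thus suffices to show that, for suitable identifications, each generator evaluated on $\w L$ induces a linear map depending only on $\w$ and $a$. Each such map is $R_\w$-linear, by naturality.

\emph{Step 3: the generators.} Dots act by multiplication. The map $\gr\tau$ kills $1$ for degree reasons, so it is determined by \eqref{eq:NH}.

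Let $\varepsilon\colon G'G\to\id$ be one of the four counits, and let $\iota\colon\id\to GG'$ be its unit. Let $z,z'$ be the dots of $G,G'$, and let $d$ be the rank of $R_{G\w}$ over $R_\w$. We have $\varepsilon z'=\varepsilon z$, so $\gr\varepsilon$ is determined by its values on $1,z,\dots,z^{d-1}$. On the simple module $\overline{\w L}$, adjunction and Lemma \ref{lem:uni} give $\varepsilon z^{d-1}\neq0$ and $\varepsilon z^d=0$. By naturality and degree, $\gr\varepsilon$ is therefore $c(\varepsilon)$ times the coefficient of $z^{d-1}$. Here $c(\varepsilon)$ is a non-zero scalar independent of $\w$.

Put $r=\gr\iota(1)\in R_{GG'\w}$. The triangle identity says that $c(\varepsilon)$ times the top coefficient of $z^ir$ over $R_{G'\w}$ equals $z'^i$, for all $i$. This determines $c(\varepsilon)r$.

Rescale the two identifications so that $c(\varepsilon_F)=c(\varepsilon_P)=1$. Then $c(\pi)$ and $c(t)$ are determined by $\pi\eta_F=1$ and $ty^2\eta_P=-1$.
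\end{proof}

\subsection{Lifting the Rickard complex}
Let $\cU$ be Lauda's $2$-category \cite{La}. Its objects are integral weights. Its $1$-morphisms are generated by $\mathsf E$ and $\mathsf F$, which raise and lower the weight by $2$. Its $2$-morphisms are combinations of planar diagrams of oriented dotted strands, with regions labelled by weights. Besides its relations \cite[Section 5]{La}, we use the following facts.
\begin{itemize}
\item[(U1)] The $1$-morphisms $P=\mathsf F1_3$ and $F=\mathsf F1_1$, the dots, and the crossing with a suitable sign form a three-weight action. Its units and counits are non-zero multiples of the cups and caps \cite[Sections 5 and 8]{La}.
\item[(U2)] For $a\geq1$, the graded modules over the rings $H^*(G(j,2a-1))$ form a representation of $\cU$ with weights $|\nu|<2a$ \cite[Section 7]{La}. Its simple module $\CC$ of weight $1$ has $F\CC=\CC[x]/(x^a)$, so it is minimal of exponent $a$.
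\item[(U3)] After splitting idempotents, every $1$-morphism is a sum of shifts of products $\mathsf E^{(i)}\mathsf F^{(j)}$ and $\mathsf F^{(j)}\mathsf E^{(i)}$ \cite[Section 9]{La}.
\item[(U4)] The Rickard complex $\cdots\to\mathsf F^{(3)}\mathsf E^{(2)}1_1\to\mathsf F^{(2)}\mathsf E1_1\to\mathsf F1_1$, with suitable shifts, induces an equivalence of bounded homotopy categories in every idempotent complete additive $2$-representation with finitely many non-zero weights \cite{CR,Ro,Ve}. Its $i$-th term is a summand of a shift of $F(PP^*)^i$.
\end{itemize}

\begin{lem}\label{lem:full}
Every $2$-morphism of $\cU$ between words in the weights $3,1,-1$ is the value of an expression.
\end{lem}

\begin{proof}
We must rewrite each diagram using regions of these three weights only. Treat closed components as labels in $\End^*(1_\nu)$ attached to regions. Such a label is a polynomial in dotted circles, and the circles may all be given either orientation. So labels in the weights $3,1,-1$ can be written within these weights.

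Suppose that the largest weight of a region is $\nu+2\geq5$. Bubble slides move all labels out of the regions of this weight. These regions are then polygons with cyclically oriented sides, and each corner is opposite a region of weight $\nu-2$. Dots slide off their sides, modulo diagrams with fewer corners. As $\nu\geq0$, the identity of $\mathsf{FE}1_\nu$ is, up to sign, a composite of two crossings passing through $\mathsf{EF}1_\nu$. This cuts a polygon along a diagonal, so we may assume that each polygon has at most three corners.

A polygon without corners is a label in a region of weight $\nu$. One with a single corner is removed by the curl relation, and one with two corners by the relation decomposing $\mathsf{EF}1_\nu$. For a triangle we use the braid relation for alternately oriented strands. It replaces the triangle by one of weight $\nu-4\geq-1$, plus diagrams involving only the weights $\nu$ and $\nu-2$. Thus the weight $\nu+2$ is eliminated. By induction we remove all weights above $3$. The symmetric argument removes those below $-1$, and creates none above $3$.
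\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $\cW$ be the $2$-category whose $1$-morphisms are finite sums of shifts of words in the given action, and whose $2$-morphisms are matrices of values of expressions. Choose $a_0\geq2$ with $x^{a_0}=0$. Let $\overline\cU$ be the quotient of $\cU$ by the ideal generated by the identities of the $1_\nu$ with $|\nu|>2a_0$. Let $\cN\subset\cW$ be the $2$-ideal of values of those expressions which vanish in $\overline\cU$. By Lemma \ref{lem:full}, $\cW/\cN$ is a quotient of the full subcategory of $\overline\cU$ on sums of shifts of words.

\emph{Step 1: $\cN$ contains no non-zero idempotent.} Let $e\in\cN$ be a non-zero idempotent, with image the functor $K$. After composing with $P,F,P^*$ or $F^*$ we may assume that $K$ goes from $\cC$ to $\cC$; it stays non-zero by Lemma \ref{lem:bubble}.

Consider the full subcategories of $\cB,\cC,\cD$ formed by the summands of sums of shifts of the objects $\w KV$, for all words $\w$ and all $V\in\cC$. They are Krull--Schmidt, with finite dimensional graded Hom spaces, and they are stable under the four functors. Their categories of modules (contravariant linear functors to vector spaces) form a representation. Let $L$ be a minimal module. Its exponent is at most $a_0$. By (U2) and Proposition \ref{prop:univ}, the ideal $\cN$ vanishes on $\w L$ for every word $\w$. The adjoint of $e$ lies in $\cN$, so $K^*\w L=0$ for every $\w\colon\cC\to\cC$.

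On the other hand, $L$ receives a non-zero map from a shift of some representable module $\w KV$. Now $KV$ is a summand of $KV'$, where $V'=K^*KV$ belongs to our subcategory. So
\[\Hom^*(V',K^*\w^*L)=\Hom^*(\w KV',L)\neq0,\]
a contradiction.

\emph{Step 2: $\cN$ is nilpotent for vertical composition.} Every homogeneous endomorphism in $\cN$ is nilpotent. In degree $0$ this follows from Step 1 and Fitting's lemma, and in other degrees from finite dimensionality. So idempotents and direct summands lift from $\cW/\cN$ to $\cW$. By (U3), there is a finite list of words such that every word is a summand of a sum of their shifts in $\overline\cU$. The same then holds in $\cW$. The graded endomorphism algebras of sums of these words are finite dimensional. Hence the vertical powers $\cN^r$, which are again $2$-ideals, vanish for large $r$. From now on we split idempotents in $\cW$.

\emph{Step 3: lifting the complex.} Apply (U4) to the action of $\overline\cU$ on its own $1$-morphisms. We obtain a bounded complex $\overline\Theta$ over $\cW/\cN$, ending with $F$, for which the unit $\id\to\overline\Theta^*\overline\Theta$ is a homotopy equivalence. Lift its terms and its differential $d$ to $\cW$.

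Suppose that $d^2\in\cN^r$. Then $d^2$ defines a $2$-cocycle in the Hom complex
\[
(\cN^r/\cN^{r+1})(\overline\Theta,\overline\Theta)\cong(\cN^r/\cN^{r+1})(\id,\overline\Theta^*\overline\Theta)\simeq(\cN^r/\cN^{r+1})(\id,\id).
\]
This complex has cohomology only in degree $0$. So we can correct $d$ to achieve $d^2\in\cN^{r+1}$. After finitely many steps we obtain a complex $\Theta^\bullet$ over $\cW$. The cone of its unit is contractible modulo $\cN$, hence contractible. Therefore
\begin{equation}\label{eq:htpy}
\id\longrightarrow(\Theta^\bullet)^*\Theta^\bullet\quad\text{is a homotopy equivalence.}
\end{equation}

\emph{Step 4: totalizing.} For each $q$, form the complex $\Hom^q(\Theta^\bullet,\Theta^\bullet)$ of all degree $q$ morphisms between the kernels $\Theta^i$. By adjunction and \eqref{eq:htpy}, it has cohomology only in degree $0$. We lift $\Theta^\bullet$ to a twisted complex of kernels by constructing maps $\Theta^i\to\Theta^{i+r}$ of degree $1-r$, inductively on $r$. Those with $r=2$ exist because $d^2=0$. For $r\geq3$, the obstruction lies in the $r$-th cohomology of $\Hom^{2-r}(\Theta^\bullet,\Theta^\bullet)$, provided that we allow the previous maps to be changed by cocycles. It therefore vanishes. Let $\Theta$ be the total kernel.

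For $V,V'\in\cC$, the space $\Hom^*(\Theta V,\Theta V')$ is computed by a spectral sequence whose first page is the complex $\Hom^*(\Theta^\bullet V,\Theta^\bullet V')$. By \eqref{eq:htpy}, the natural map from $\Hom^*(V,V')$ is an isomorphism onto the second page. So $\Theta$ is fully faithful.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Take $k=n$ in Section 3. Proposition \ref{prop:rel} gives (A1) and (A2). The left adjoints of $F$ and $P$ are $F^*$ and $P^*[4]$. So $\pi$ and $\zeta$ correspond to elements of $\End^0(F)=\CC$ and $\End^0(P)=\CC$. Clearly $\pi\neq0$. Also $\zeta\neq0$, since otherwise $x$ would come from $\End^2(\id_\cC)$. This proves (A3).

Theorem \ref{thm:three} now gives a fully faithful functor $D^b(M,\theta^{-n})\to\cA^{[n]}$. Its image is admissible, and hence is an orthogonal summand of the Calabi--Yau category $\cA^{[n]}$. Since $HH^0(\cA^{[n]})=\CC$, the functor is an equivalence.
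\end{proof}

\section{Hodge structures}

To pass from the sextic to the cube we use the other case of Section 3.

\begin{prop}\label{prop:sph}
For $n=3$ and $k=l=2$, the map $(\eta_P,y\eta_P)\colon\id\oplus\id[-2]\to P^*P$ is an isomorphism.
\end{prop}

\begin{proof}
Here $s$ is invertible, and the left adjoints of $P$ and $F$ are $P^*[2]$ and $F^*[-2]$. The element $\zeta=s^{-1}\eta_F$ of $\Hom^2(\id,PP^*)\cong\End^0(P)=\CC$ is non-zero. So it is the unit of an adjunction $P^*[2]\dashv P$; let $t$ be the counit. For $z\in\End^*(FP)$ put
\[\widehat z=s^{-1}P\circ F^*z\circ\eta_FP\colon P\to PP^*P.\]
Then $\widehat1=\zeta P$, and $\widehat{b\tau b'}=P(b\eta_P)\circ b'$ for $b,b'\in\End^*(P)$.

The morphism $Pt\circ s^{-1}P\circ F^*\tau$ lies in $\Hom^{-2}(F^*FP,P)\cong\End^{-4}(FP)=0$. So $Pt\circ\widehat{\tau x}=0$, and the relation $\tau x=y\tau+1$ gives $ty\eta_P=-1$. Moreover $t\eta_P\in HH^{-2}(\cB)=0$. Composing $(\eta_P,y\eta_P)$ with $(t,ty)$ thus gives an invertible triangular matrix, so $(\eta_P,y\eta_P)$ is split injective.

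In particular $\End^*(P)$ contains $HH^*(\cB)\oplus HH^*(\cB)y$, of dimension $648$. For $K3^{[3]}$ type, the sums $\sum_qh^{i,q}$ are $4,64,508$ for $i=0,1,2$ \cite{GS}. By \eqref{eq:ends} and (b),
\[\dim\End^*(P)\leq3\cdot4+2\cdot64+508=648.\]
Hence $y^2+c_1y+c_2=0$ for some $c_1,c_2\in HH^*(\cB)$. The proof of Lemma \ref{lem:transport}(2) uses only \eqref{eq:NH}, and gives $x+y+c_1=0$ on $FP$. Therefore $1=-(y+c_1)\tau-\tau y$, which means
\[\zeta P=-P\bigl((y+c_1)\eta_P\bigr)-P\eta_P\circ y.\]
Apply $P^*$ and compose with $tP^*P$. The triangle identity gives
\[\id_{P^*P}=-(y+c_1)\eta_P\circ t-\eta_P\circ ty.\]
So $(\eta_P,y\eta_P)$ is also split surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $X$ and $Y$ from Proposition \ref{prop:mod}, with universal objects $\cE_X$ and $\cE_Y$. Fix an object $E$ of class $\lambda_1$. The line bundles
\[\cL_X=\det\RHom(E,\cE_X)^{-1},\qquad\cL_Y=\det\RHom(E,\cE_Y)^{-1}\]
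have weight $2$. So both Brauer classes have trivial square, and (1) follows from Theorem \ref{thm:all}. We use $\cL_X$ and $\cL_Y$ to identify complexes of weight $-2$ with untwisted complexes.

Let $\Theta\colon D^b(X)\to\Ku(A)^{[2]}$ be the equivalence constructed in Section 4, and put
\[
\Psi(U)=\RHom\bigl((\cE_Y[1])^{\boxtimes2},U\bigr)^{\mathfrak S_2}\otimes\cL_Y,\qquad S=\Psi\Theta.
\]
Up to a line bundle, $\Psi$ is the functor $P$ of Proposition \ref{prop:sph} for the family $(\cE_Y[1])^\vee$. Hence $S^*S\cong\id\oplus\id[-2]$, and the cone of the unit is $[-2]$. The right adjoint of $S$ is the left adjoint shifted by $-2$. These two facts imply that $S$ is spherical \cite{Ad,Me}, which proves (2).

For (3), note that in the construction of $\Theta$ we have $\cB=D^b(\mathrm{pt})$ and $P^*=R\Gamma(X,-)$. So all terms of $\Theta$ other than $F$ are summands of kernels $\cO_X\boxtimes G$. Such a summand has the same form, because $H^{>0}(X,\cO_X)$ generates a nilpotent ideal of endomorphisms. Thus, modulo a class pulled back from $Y$, we have in K-theory
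\[
[\cS]=\bigl[\Sym^2\cR\otimes(\cL_X^{-1}\boxtimes\cL_Y)\bigr],\qquad\cR=\RHom(\cE_Y[1],\cE_X).
\]
The complex $\cR$ has rank $(\lambda_1+\lambda_2,\lambda_1)=2$. We take rational Chern classes on the gerbes, normalized by $c_1(\cL_X)=c_1(\cL_Y)=0$. Then
\[c_1(\Sym^2\cR)=3c_1(\cR),\qquad\ch_2(\Sym^2\cR)=4\ch_2(\cR)+\tfrac12c_1(\cR)^2.\]

For $w$ in the Mukai lattice put $\vartheta_X(w)=c_1\RHom(w,\cE_X)$, and define $\vartheta_Y$ likewise. Up to sign, these extend the Mukai isometries. We have $\vartheta_X(\lambda_1)=0$, and $\vartheta_X(\lambda_2)$ is, up to sign, the polarization. The $H^2(X)$-components of $c_1(\cR)$ and $c_1(\cS)$ are therefore multiples of the polarization. So the squares of these classes contribute nothing on primitive classes.

By Riemann--Roch, the component of $\ch_2(\cR)$ in $H^2(X)\otimes H^2(Y)$ is $\pm\sum_i\vartheta_X(e_i)\otimes\vartheta_Y(e_i^\vee)$, where $(e_i)$ and $(e_i^\vee)$ are dual bases of the Mukai lattice. Hence $c_2(\cS)$ sends $\vartheta_X(w)$ to $\pm4\vartheta_Y(w)$ for $w\in\Lambda$, with a sign independent of $w$. By Proposition \ref{prop:mod}, both $\vartheta_X$ and $\vartheta_Y$ restrict to Hodge isometries from $\Lambda$ onto the primitive lattices. This proves (3), with $\phi=\pm\vartheta_Y\vartheta_X^{-1}$.
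\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $v=a\lambda_1+b\lambda_2$. Since $a$ and $b$ are coprime, some $w\in\langle\lambda_1,\lambda_2\rangle$ has $(v,w)=2$. Then $\det\RHom(w,\cE)$ has weight $-2$, so $\theta^2=1$. The integer $n=a^2+b^2+1$ is even, and Theorem \ref{thm:all} gives the result.
\end{proof}

\begin{thebibliography}{BLM+}
\bibitem[Ad]{Ad} N. Addington, \emph{New derived symmetries of some hyperk\"ahler varieties}, Algebr. Geom. 3 (2016).
\bibitem[AT]{AT} N. Addington, R. Takahashi, \emph{A categorical $\mathfrak{sl}_2$ action on some moduli spaces of sheaves}, Trans. Amer. Math. Soc. 375 (2022).
\bibitem[ABL]{ABL} R. Anno, V. Baranovsky, T. Logvinenko, \emph{The Hochschild homology of a noncommutative symmetric quotient stack}, arXiv:2512.25039.
\bibitem[BLM+]{BLM} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).
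\bibitem[BM]{BM} A. Bayer, E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
\bibitem[BH]{BH} A. Bottini, D. Huybrechts, \emph{Derived categories of Fano varieties of lines}, arXiv:2501.03534.
\bibitem[Br]{Br} J. Brundan, \emph{On the definition of Kac--Moody 2-category}, Math. Ann. 364 (2016).
\bibitem[BSW]{BSW} J. Brundan, A. Savage, B. Webster, \emph{Heisenberg and Kac--Moody categorification}, Selecta Math. 26 (2020).
\bibitem[CL]{CL} S. Cautis, A. Lauda, \emph{Implicit structure in 2-representations of quantum groups}, Selecta Math. 21 (2015).
\bibitem[CR]{CR} J. Chuang, R. Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008).
\bibitem[DK1]{DK1} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: classification and birationalities}, Algebr. Geom. 5 (2018).
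\bibitem[DK2]{DK2} O. Debarre, A. Kuznetsov, \emph{Gushel--Mukai varieties: linear spaces and periods}, Kyoto J. Math. 59 (2019).
\bibitem[DK3]{DK3} O. Debarre, A. Kuznetsov, \emph{Double covers of quadratic degeneracy and Lagrangian intersection loci}, arXiv:1803.00799.
\bibitem[GS]{GS} L. G\"ottsche, W. Soergel, \emph{Perverse sheaves and the cohomology of Hilbert schemes of smooth algebraic surfaces}, Math. Ann. 296 (1993).
\bibitem[HS]{HS} M. Hartlieb, S. Shah, \emph{Twisted Arinkin transforms and derived categories of moduli spaces on Kuznetsov components}, arXiv:2603.11350.
\bibitem[IKKR]{IKKR} A. Iliev, G. Kapustka, M. Kapustka, K. Ranestad, \emph{EPW cubes}, J. Reine Angew. Math. 748 (2019).
\bibitem[KKM]{KKM} G. Kapustka, M. Kapustka, G. Mongardi, \emph{EPW sextics vs EPW cubes}, arXiv:2202.00301.
\bibitem[KS]{KS} K. Kemboi, E. Segal, \emph{The Fano of lines, the Kuznetsov component, and a flop}, preprint (2025).
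\bibitem[KP1]{KP1} A. Kuznetsov, A. Perry, \emph{Derived categories of Gushel--Mukai varieties}, Compos. Math. 154 (2018).
\bibitem[KP2]{KP2} A. Kuznetsov, A. Perry, \emph{Categorical cones and quadratic homological projective duality}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
\bibitem[La]{La} A. Lauda, \emph{A categorification of quantum $\mathfrak{sl}(2)$}, Adv. Math. 225 (2010).
\bibitem[LPZ]{LPZ} C. Li, L. Pertusi, X. Zhao, \emph{Twisted cubics on cubic fourfolds and stability conditions}, Algebr. Geom. 10 (2023).
\bibitem[LB]{LB} L. Li Bassi, \emph{The categorical Hilbert square and the two double EPW sextics of a Gushel--Mukai fourfold}, arXiv:2612.00526.
\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric products of an algebraic curve}, Topology 1 (1962).
\bibitem[Ma]{Ma} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Springer Proc. Math. 8 (2011).
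\bibitem[MM]{MM} E. Markman, S. Mehrotra, \emph{Integral transforms and deformations of K3 surfaces}, arXiv:1507.03108.
\bibitem[Me]{Me} C. Meachan, \emph{A note on spherical functors}, Bull. Lond. Math. Soc. 53 (2021).
\bibitem[No]{No} V. Nordstr\"om, \emph{A decomposition theorem for the Hochschild homology of symmetric powers of a dg category}, arXiv:2511.03269.
\bibitem[O1]{O1} K. O'Grady, \emph{Irreducible symplectic 4-folds and Eisenbud--Popescu--Walter sextics}, Duke Math. J. 134 (2006).
\bibitem[O2]{O2} K. O'Grady, \emph{Double covers of EPW-sextics}, Michigan Math. J. 62 (2013).
\bibitem[O3]{O3} K. O'Grady, \emph{Periods of double EPW-sextics}, arXiv:1203.6495.
\bibitem[PPZ]{PPZ} A. Perry, L. Pertusi, X. Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. 26 (2022).
\bibitem[Pe1]{Pe1} L. Pertusi, \emph{On the double EPW sextic associated to a Gushel--Mukai fourfold}, arXiv:1709.02144.
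\bibitem[Pe2]{Pe2} L. Pertusi, \emph{Noncommutative varieties and stability conditions: an overview}, arXiv:2602.24016.
\bibitem[Ri]{Ri} F. Rizzo, \emph{On the geometry of singular EPW cubes}, arXiv:2405.13472.
\bibitem[Ro]{Ro} R. Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.
\bibitem[Ve]{Ve} L. Vera, \emph{Faithfulness of simple 2-representations of $\mathfrak{sl}_2$}, preprint (2020).
\bibitem[Zh]{Zh} R. Zhang, \emph{A twisted derived category of hyper-K\"ahler varieties of $K3^{[n]}$-type}, arXiv:2502.02143.
\end{thebibliography}

\end{document}
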